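\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\swapnumbers
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{coro}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{propos}[subsection]{Proposition}
\newtheorem{defn}[subsection]{Definition}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\newcommand{\G}{\mathbf G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cA}{\mathcal A}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fw}{\mathfrak w}
\newcommand{\fm}{\mathfrak m}
\newcommand{\sU}{\mathsf U}
\newcommand{\D}{\mathsf D}
\newcommand{\Ex}{\mathbb E}
\newcommand{\vare}{\varepsilon}
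\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\df}{def}

\begin{document}
\title[Unipotent flows in positive characteristic]{Polynomially effective equidistribution of unipotent flows in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an effective form of Ratner's equidistribution theorem, with a polynomial error term, over the field $\mathbb F_q((1/T))$. It applies to unipotent groups $U=\exp\fu$ of any dimension, acting on arithmetic quotients of semisimple subgroups of $\SL_N$ in characteristic $p\geq 2N-1$. A large piece of a $U$-orbit equidistributes with a power saving unless a rational subalgebra of small height obstructs it. There is no restriction on the rank, on the centralizer of $U$, or on the intermediate subgroups.

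As an application, we obtain a polynomial rate in the Oppenheim conjecture for ternary forms in characteristic $p\geq5$.
\end{abstract}
\maketitle

\section{Introduction}

The theorems of Ratner \cite{Ra1,Ra2}, extended to $p$-adic groups by Ratner and by Margulis and Tomanov \cite{MT}, describe the distribution of every unipotent orbit on a homogeneous space of finite volume. They left two basic problems open. One is to give a rate. The other is to treat local fields of positive characteristic. This paper addresses the two problems together.

In characteristic zero, Lindenstrauss, Margulis, Mohammadi and Shah \cite{LMMS} made the linearization method of Dani and Margulis \cite{DM} effective. Their avoidance principle identifies what should be the only obstruction to equidistribution at a polynomial rate: a rational subgroup of small height which the whole orbit follows. Polynomial density and equidistribution theorems have since been proved in groups of rank two \cite{LM,LMW,Ya,LMWY}, in forms of $\SL_2^n$ \cite{LMY}, and for horospherical subgroups of certain maximal semisimple subgroups \cite{Lin}. Most of these proofs rest on projection theorems from fractal geometry.

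In positive characteristic even the qualitative literature covers only special cases. These include horospherical groups \cite{Mo1}, their joinings \cite{EM}, semisimple groups in large characteristic \cite{EG}, and the Oppenheim conjecture \cite{Mo2}. A recurring difficulty is that the local field has closed subfields of finite index. The same subfields are counterexamples to the usual discretized sum-product estimates.

We show that, when the characteristic is large in an explicit sense, the obstruction of \cite{LMMS} is the only one. The proof uses entropy inequalities in place of projection theorems.

Let $q$ be a power of a prime $p$, and put
\[
\cZ=\mathbb F_q[T],\quad F=\mathbb F_q(T),\quad K=\mathbb F_q((1/T)),\quad \cO=\mathbb F_q[[1/T]],\quad |T|=q.
\]
Let $\G\subset\SL_N$ be a connected semisimple $F$-group and let $\g=\Lie(\G)(K)$. Let $G\subset\G(K)$ be the image of the $K$-points of the simply connected cover. Let $\Gamma$ have finite index in $G\cap\SL_N(\cZ)$, and let $m_X$ be the invariant probability measure on $X=G/\Gamma$. Finally, let $\fu\subset\g$ be a subalgebra consisting of nilpotent matrices, and put $U=\exp\fu$.

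\medskip
\noindent\textbf{We assume throughout that}
\begin{enumerate}
\item[(a)] $p\geq2N-1$, and $\exp w\in\G$ for every nilpotent $w\in\Lie(\G)$;
\item[(b)] every $F$-simple factor of $\G$ is $K$-simple and $K$-isotropic;
\item[(c)] $\fu$ is not contained in a proper ideal of $\g$.
\end{enumerate}
\medskip

The condition on exponentials holds for the classical groups in their natural representations, for adjoint groups in the adjoint representation, and for products of these. Condition (b) lets us quote a mixing estimate. Condition (c) is necessary for $U$ to have a dense orbit.

Write $\|\;\|$ for the max norm on matrices and on their exterior powers. For $n\geq0$, let $\fu_n$ be the $\cO$-Lie algebra generated by $\{z\in\fu:\|z\|\leq q^n\}$. Then $U_n=\exp\fu_n$ is a compact open subgroup of $U$. Integrals over compact groups are taken against Haar probability measure. Put $G_s=\{g\in G:\|g-1\|\leq q^{-s}\}$.

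We call $g\Gamma$ \emph{generic} if $\Ad(g^{-1})\fu$ lies in no proper subalgebra of $\g$ defined over $F$. Here is a first consequence of our main theorem.

\begin{thm}\label{thm:generic}
The orbit of $x=g\Gamma$ under $U$ is dense if and only if $x$ is generic. In that case $\int_{U_n}f(ux)\,du\to\int f\,dm_X$ for all $f\in C_c(X)$.

If in addition $\Ad(g^{-1})\fu$ is spanned by matrices which are algebraic over $F$, then there is $\kappa>0$ such that, for every locally constant $f\in C_c(X)$,
\[
\int_{U_n}f(ux)\,du=\int f\,dm_X+O_{f,x}(q^{-\kappa n}).
\]
\end{thm}

\subsection{The effective theorem}
Put $\g(\cZ)=\g\cap M_N(\cZ)$ and
\[
X_s=\{g\Gamma:\|\Ad(g)v\|\geq q^{-s}\text{ for all }0\neq v\in\g(\cZ)\}.
\]
These compact sets exhaust $X$. For an $F$-subalgebra $\fm\subset\g$, let $\mathbf v_\fm$ be the wedge product of a $\cZ$-basis of $\fm\cap\g(\cZ)$. Following \cite{LMMS}, put $\eta_\fm(g)=g\mathbf v_\fm$.

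\begin{thm}\label{thm:main}
There is a constant $A$, depending only on $\G$, $\Gamma$ and $U$, with the following property. Let $s\geq A$ and $n\geq As$ be integers, and let $g\Gamma\in X_s$. Then one of the following holds.
\begin{enumerate}
\item For every bounded $G_s$-invariant function $f$ on $X$,
\[
\Bigl|\int_{U_n}f(ug\Gamma)\,du-\int f\,dm_X\Bigr|\leq q^{-s}\|f\|_\infty .
\]
\item There is a proper $F$-subalgebra $\fm\subset\g$ such that, for all $u\in U_n$ and $z\in\fu_0$,
\[
\|\eta_\fm(ug)\|\leq q^{As}\qquad\text{and}\qquad\|z\wedge\eta_\fm(ug)\|\leq q^{As-n}.
\]
\end{enumerate}
\end{thm}

Alternative (2) corresponds to alternative (2) of \cite[Thm.~3.2]{LMMS}. The theorem covers, for instance, every flow $\exp(tz)$ with $z\neq0$ nilpotent on $\SL_N(K)/\SL_N(\cZ)$, as well as products of such flows.

We do not treat small characteristic, or unipotent groups such as $\{(u(t),u(t^p))\}$ which are not exponentials of their Lie algebras. We have not computed $A$.

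\subsection{Quadratic forms}
Mohammadi \cite{Mo2} proved the Oppenheim conjecture over $K$, and Han and Soffer Aranov \cite{HS} proved a quantitative version for random forms. The next theorem gives a rate for each individual form. Its real counterpart is in \cite{LMWY}.

\begin{thm}\label{thm:opp}
Let $p\geq5$, and let $Q$ be a nondegenerate isotropic quadratic form on $K^3$. There is $A=A(Q)$ such that, for all $s\geq A$ and $n\geq As$, one of the following holds.
\begin{enumerate}
\item For every $\beta\in K$ with $|\beta|\leq q^s$, there is a primitive $v\in\cZ^3$ with $\|v\|\leq q^n$ and $|Q(v)-\beta|\leq q^{-s}$.
\item There are a form $Q'\neq0$ over $\cZ$ and $\lambda\in K$ with $\|Q'\|\leq q^{As}$ and $\|Q'-\lambda Q\|\leq q^{As-n/3}$.
\end{enumerate}
If $Q$ has algebraic coefficients and is not a multiple of a form over $F$, then, for a suitable $A$, {\rm(1)} always holds.
\end{thm}

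\subsection{Ingredients of the proof}
One reduces to a one-parameter group. It lies in a copy $H$ of $\SL_2$ and is expanded by a diagonal element $a\in H$. We show that a long orbit rarely visits any given set of polynomially small measure and polynomial complexity. Mixing then gives equidistribution; compare \cite{Ve,LMW}. We prove this non-concentration for every $a$-graded group $W$ between the flow and the horospherical group of $a$, by descending induction on $\dim W$. There are two main ingredients.

The first is Proposition~\ref{prop:mono}. It says that expanding a measure by $a$ produces at least as much entropy as averaging it over $H(\cO)$. Since entropy at a given scale is bounded, most pieces of an orbit are therefore nearly $H(\cO)$-invariant in the sense of entropy. Submodularity was used for subcritical projection estimates by B\'enard and He \cite{BH} and by Lin \cite{Lin}, and Lemma~\ref{lem:polar} is an estimate of that kind. Its proof resembles Ar\i kan's polarization \cite{Ar}. Here we iterate the estimate along a martingale of scales, and we apply it modulo the flow direction.

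The second is Lemma~\ref{lem:tori}. A closing lemma supplies two nearly invariant pieces which differ by a horospherical element $\varphi\notin W$. One piece is then nearly invariant under a torus and under its conjugate by $\varphi$, and this forces near invariance in a new unipotent direction. That direction is a full $K$-line, so subfields never appear.

Deriving extra invariance from two nearby points goes back to Margulis and Ratner, and was made polynomially effective for closed orbits in \cite{EMV}. Magnifying the displacement by $a$ is in the spirit of \cite{BQ}. The groups $\cF_j$ of \S\ref{sec:tubes} are finite-precision versions of a group used in \cite{MT}. Our use of entropy is close to Hochman's \cite{Ho}. A closing lemma over $\mathbb R$ is proved in \cite{LMMSW}.

\section{Notation}

\subsection{}
Put $\pi=1/T$, $d=\dim\G$ and $\omega=2N-2$, so that $\omega<p$. Logarithms are to base $q$. Implied constants, and small constants $c>0$, depend only on $\G$, $\Gamma$ and $U$ unless we indicate otherwise. We write $gv$ for the action of $G$ on $\g$, on $\g^*$, and on their tensor and exterior powers.

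By (a), $p$ is a very good prime for $\G$. Hence $G$ is open in $\G(K)$, and $\g$ is the direct sum of simple ideals, the Lie algebras of the simple factors. In particular, $\g$ and $\g^*$ have finitely many $\g$-invariant subspaces, and these are $G$-invariant.

There are finitely many nilpotent orbits, and the orbit maps are smooth \cite[\S2]{Ja}. So one orbit contains a Zariski dense open subset of $\fu$. Fix $z\in\fu_0$ in this subset, with nonzero projection to each simple ideal. By the implicit function theorem, every element of $\fu$ close to $z$ equals $\Ad(k)z$ for some $k\in G$ close to $1$. Put
\[
u(t)=\exp(tz),\qquad \sU_n=\{u(t):|t|\leq q^n\}\quad(n\in\mathbb Z).
\]

\subsection{}\label{sec:sl2}
By \cite{Mc}, $z$ belongs to an $\mathfrak{sl}_2$-triple in $\g$. Let $\h$ be its span. Since $N<p$, the $\h$-module $K^N$ is a direct sum of modules $\Sym^kK^2$. This defines a homomorphism $\psi:\SL_2\to\SL_N$ which sends the upper unipotent group to $\{u(t)\}$. By (a), its image lies in $\G$. Put
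\begin{gather*}
H=\psi(\SL_2(K)),\qquad H_0=\psi(\SL_2(\cO)),\qquad a=\psi(\operatorname{diag}(T,T^{-1})),\\
A_0=\{\psi(\operatorname{diag}(\alpha,\alpha^{-1})):\alpha\in\cO^\times\}.
\end{gather*}

From now on, norms and the groups $G_s$ refer to the monomial basis of $\bigoplus\Sym^kK^2$. This changes norms by a bounded factor. The sets $\g(\cZ)$ and $U_n$ are not changed. We have $\|z\|=1$ and $H_0\subset G_0$, and each $G_s$ is normal in $G_0$. For a subspace $\mathfrak v\subset\g$, write $\mathfrak v_\cO$ for its unit ball.

Let $\g_\lambda$ be the subspace on which $a$ acts by $T^\lambda$. Then $|\lambda|\leq\omega$ and $z\in\g_2$. As all weights are less than $p$, the module $M_N(\mathbb F_p)$ is a sum of absolutely simple modules $\Sym^k$ with $k\leq\omega$. Every $\h_\cO$-submodule of $M_N(\cO)=M_N(\mathbb F_p)\otimes\cO$ therefore has the form $\bigoplus_k\Sym^k\otimes M_k$. So there is an equivariant projection $\operatorname{pr}:M_N(\cO)\to\g_\cO$, and
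\[
\g_\cO=\h_\cO\oplus V_1\oplus\dots\oplus V_r,\qquad V_i\cong\Sym^{k_i}\cO^2.
\]
Put $\lg g=\operatorname{pr}(g-1)$. This map commutes with conjugation by $H$. For large $n$ it is a bijection $G_n\to\pi^n\g_\cO$, and it induces a group isomorphism $G_n/G_{2n}\cong\pi^n\g_\cO/\pi^{2n}\g_\cO$.

Put $\g^+=\bigoplus_{\lambda>0}\g_\lambda$ and $G^+=\exp\g^+_\cO$. On $\g^+$ the exponential, logarithm and Campbell--Hausdorff series are polynomials over $\mathbb F_p$. For $m\geq1$, let $P_m$ be the group of elements of $G_m$ with no component of positive weight. The block triangular decomposition gives
\[
G_m=P_m(G^+\cap G_m),\qquad aP_ma^{-1}\subset P_m;
\]
see \cite[Prop.~2.1.8]{CGP}.

\subsection{}
We often use the Remez inequality \cite{KT}. If $f$ is a nonzero vector-valued polynomial of bounded degree in a bounded number $k$ of variables, then its coefficients are $O(\sup_{\cO^k}\|f\|)$, and
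\begin{equation}\label{eq:remez}
\bigl|\{t\in\cO^k:\|f(t)\|\leq\vare\sup\nolimits_{\cO^k}\|f\|\}\bigr|\ll\vare^c.
\end{equation}
We also need the following three results. For a discrete $\cZ$-module $\Delta$, we write $\|\Delta\|$ for the norm of the wedge product of a basis.

\begin{thma}[Non-divergence; \cite{KT,Gh}, after \cite{KM}]
Let $\phi:K^k\to\mathrm{GL}_d(K)$ be a polynomial map. Suppose that $\sup_{t\in\cO^k}\|\phi(t)\Delta\|\geq1$ for every nonzero primitive submodule $\Delta\subset\cZ^d$. Then, for $0<\vare<1$, the set of $t\in\cO^k$ for which $\phi(t)\cZ^d$ has a nonzero vector of norm at most $\vare$ has measure $O(\vare^c)$. The constants depend only on $q$, $k$, $d$ and $\deg\phi$.
\end{thma}

\begin{thmb}[Greenberg \cite{Gr}]
For every finite system of polynomial equations over $\cO$ there is $C$ such that, for all $n\geq1$, every solution modulo $\pi^{Cn}$ is congruent modulo $\pi^n$ to a solution in $\cO$.
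\end{thmb}

\begin{thmc}[Mixing]
If $f_1,f_2\in L^2(X)$ are $G_n$-invariant with $n\geq1$, and $h\in H$, then
\[
\Bigl|\int f_1(hx)f_2(x)\,dm_X-\int f_1\,dm_X\int f_2\,dm_X\Bigr|\leq q^{O(n)}\|h\|^{-c}\|f_1\|_2\|f_2\|_2 .
\]
\end{thmc}

For simple $\G$, Theorem C follows from the spectral gap of Bekka and Lubotzky \cite{BL} and the standard bounds on matrix coefficients; see \cite[Ch.~5]{GN} and \cite[\S2]{AGP}. In general, (b) shows that $X$ is finitely covered by a product of such quotients, and $H$ projects nontrivially to each factor.

\section{The Diophantine condition and an avoidance principle}

Let $\Lambda\subset\g^*$ be the lattice dual to $\g(\cZ)$. For $x=g\Gamma$, put $\Lambda_x=g\Lambda$.

\begin{defn}
For an integer $h\geq1$, let $\cD_\fu(h)$ be the set of $x\in X$ such that
\[
\|\xi|_\fu\|\geq q^{-2dh}\qquad\text{for all }0\neq\xi\in\Lambda_x\text{ with }\|\xi\|\leq q^h.
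\]
Define $\cD(h)$ in the same way with $Kz$ in place of $\fu$, and put $\cD[h_1,h_2]=\bigcap_{h_1\leq h\leq h_2}\cD(h)$.
\end{defn}

The set $\cD(h)$ is $G_n$-invariant when $n>(2d+1)h$.

Suppose that $x$ lies in $\cD_\fu(h)$, in $\cD(h)$ or in $X_h$. By Minkowski's theorem over $K$, the lattice $\Lambda_x$ has a basis whose matrix and inverse matrix have norm $q^{O(h)}$. We call such a basis, and its dual, \emph{reduced}. An element of $G_{Ch}$ which fixes $x$, with $C$ large, acts trivially on this basis. It is therefore central, and hence trivial, because the center has order prime to $p$. It follows that
\begin{equation}\label{eq:cell}
m_X(G_nx)\geq q^{-O(n+h)}\qquad(n\geq0).
\end{equation}

Our Diophantine condition is linear, so the analogue of the avoidance principle of \cite{LMMS} follows directly from Theorem A. Call a primitive submodule $\Delta\subset\Lambda$ \emph{non-invariant} if its span is not $G$-invariant. The next two results also hold with $(Kz,\sU_n)$ in place of $(\fu,U_n)$, by the same proofs.

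\begin{propos}\label{prop:avoid}
Let $g\in G$ and $n\geq0$, and let $h$ be large. Then either
\[
|\{u\in U_n:ug\Gamma\notin\cD_\fu(h)\}|\ll q^{-ch},
\]
or some non-invariant $\Delta$ satisfies $\|ug\Delta\|\leq q^{2dh}$ for all $u\in U_n$.
\end{propos}

\begin{proof}
Choose $b\in\mathrm{GL}(\g^*)$, diagonal in an orthonormal basis adapted to the annihilator of $\fu$, such that
\[
\|b\xi\|=\max\bigl(q^{-2h}\|\xi\|,\ q^{(2d-1)h}\|\xi|_\fu\|\bigr).
\]
If $ug\Gamma\notin\cD_\fu(h)$, then $bug\Lambda$ has a nonzero vector of norm at most $q^{-h}$. Parametrize $U_n$ using an $\cO$-basis of $\fu_n$ and apply Theorem A. Either the first alternative holds, or some primitive $\Delta\neq0$ has $\|bug\Delta\|<1$ for all $u\in U_n$. In the latter case $\|ug\Delta\|\leq q^{2dh}$.

There are finitely many invariant $\Delta\neq0$, and $G$ fixes their wedge products. By (c), none of them annihilates $\fu$. So they satisfy $\|bug\Delta\|=\|b\Delta\|\gg q^{(2d-1)h-2(d-1)h}=q^h$, and they cannot occur when $h$ is large.
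\end{proof}

\begin{lemma}\label{lem:subalg}
Let $g\Gamma\in X_h$. Suppose that some non-invariant $\Delta$ satisfies $\|ug\Delta\|\leq q^h$ for all $u\in U_n$. Then there is a proper $F$-subalgebra $\fm$ such that, for all $u\in U_n$ and $z'\in\fu_0$,
\[
\|\eta_\fm(ug)\|\leq q^{O(h)},\qquad\|z'\wedge\eta_\fm(ug)\|\leq q^{O(h)-n}.
\]
\end{lemma}

\begin{proof}
Let $w$ be the wedge product of a basis of $\Delta$, and let $\fm$ be the kernel of the map $L_w:v\mapsto v\cdot w$ on $\g$. It is an $F$-subalgebra of codimension $e\geq1$. We have $\wedge^eL_w=\alpha\otimes\beta$, where $\beta\neq0$ is integral and $\alpha$ corresponds to $\mathbf v_\fm$ under $\wedge^e\g^*\cong\wedge^{d-e}\g$. By equivariance,
\begin{align*}
\|\eta_\fm(ug)\|\,\|ug\beta\|&\ll\|ugw\|^e,\\
\|z'\wedge\eta_\fm(ug)\|\,\|ug\beta\|&\ll\|z'\cdot ugw\|\,\|ugw\|^{e-1}.
\end{align*}
The polynomial $t\mapsto\exp(tz')ugw$ is bounded by $q^h$ for $|t|\leq q^n$. So its linear coefficient $z'\cdot ugw$ is $O(q^{h-n})$. Also $\|g\beta\|\geq q^{-O(h)}$, so by \eqref{eq:remez} we have $\|ug\beta\|\geq q^{-O(h)}$ on half of $U_n$. This gives both bounds on half of $U_n$, and \eqref{eq:remez} extends them to all of $U_n$.
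\end{proof}

\section{A closing lemma}

The next lemma says that a Diophantine orbit rarely returns along a group which nearly keeps $z$ in a hyperplane.

\begin{lemma}\label{lem:closing}
There is $C_1$ with the following property. Let $h$ be large. Let $\cF$ be a closed group with $\sU_0\subset\cF\subset G_0$. Suppose that some $\zeta\in\g^*$ of norm $1$ satisfies
\[
|\zeta(\Ad(f)z)|\leq q^{-C_1h}\qquad\text{for all }f\in\cF.
\]
Then, for all $x,y\in X$ and $n\geq C_1h$, the proportion of $u\in\sU_n$ with $ux\in\cF y\cap\cD[h,C_1h]$ is at most $q^{-h}$.
\end{lemma}

\begin{proof}
Suppose not, and let $\mathcal T\subset K$ be the corresponding set of times. Let $B$ be a large integer, chosen before $C_1$, and put $L_i=B^ih$ for $1\leq i\leq d^2+1$. The implied constants below do not depend on $B$.

Discard those balls of radius $q^{L_i}$ in which $\mathcal T$ has density less than $q^{-2h}$. Some point of $\mathcal T$ survives, and we may assume that it is $0$. Then $x\in\cD[h,C_1h]$. For each $t\in\mathcal T$ there is $f_t\in\cF$ such that $\gamma_t=f_t^{-1}u(t)$ fixes $x$. We use the integral structure on $\g$ dual to $\Lambda_x$, with a reduced basis.

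Let $\cA_i\subset\End(\g)$ be the unital algebra generated by the $\Ad\gamma_t$ with $t\in\mathcal T$ and $|t|\leq q^{L_i}$. For some $i\leq d^2$ we have $\cA_i=\cA_{i+1}$. Call this algebra $\cA$, and put $L=L_i$. It has a basis of words of length at most $d^2$ in the generators of $\cA_i$. These words are integral and have norm $q^{O(L)}$. Let $w$ be their wedge product.

Let $G$ act on $\End(\g)$ by left multiplication. For $t\in\mathcal T$ with $|t|\leq q^{BL}$, the element $\gamma_t$ preserves $\cA$ and its integral points. It therefore multiplies $w$ by a unit of $\cZ$, and so $\|u(t)w\|=\|f_tw\|=\|w\|$. By \eqref{eq:remez}, $\|u(t)w\|\leq q^{O(h)}\|w\|$ for all $|t|\leq q^{BL}$. The linear coefficient of this polynomial thus has norm at most $q^{O(h)-BL}\|w\|$. Since $1\in\cA$, it follows that $\ad z$ is within $q^{O(h)-BL}$ of $\cA$.

The coordinates of $v\mapsto(\ad v)\wedge w$ are elements $\xi\in\Lambda_x$ with
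\[
\|\xi\|\leq q^{O(L)},\qquad|\xi(z)|\leq q^{O(L)-BL}.
\]
If $B$ is large, and $C_1$ is large in terms of $B$, the Diophantine condition forces them all to vanish. So $\ad\g\subset\cA$.

Since $z$ generates $\g$ as an ideal, there is now $\Theta\in\cA$ with $\|\Theta\|\ll1$ and $|\zeta(\Theta z)|\gg1$. By Cramer's rule, the coefficients of $\Theta$ in our basis of words are at most $q^{O(L)}$. On the other hand, for fixed $f_1,\dots,f_k\in\cF$ with $k\leq d^2$, the polynomial
\[
(t_1,\dots,t_k)\mapsto\zeta\bigl(\Ad(f_1^{-1}u(t_1)\cdots f_k^{-1}u(t_k))z\bigr)
\]
is bounded by $q^{-C_1h}$ on $\cO^k$, because $\sU_0\subset\cF$. It is therefore bounded by $q^{O(L)-C_1h}$ when all $|t_j|\leq q^L$. Hence $|\zeta(\Theta z)|\leq q^{O(L)-C_1h}$, which is a contradiction for large $C_1$.
\end{proof}

\section{Entropy of expanding translates}

\subsection{}
Write $\KL(\nu\|\mu)=\int\log(d\nu/d\mu)\,d\nu$ for the relative entropy of two probability measures. It is jointly convex, and it does not increase when the same Markov kernel is applied to both measures. For any function $\phi$,
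\begin{equation}\label{eq:DV}
\int\phi\,d\nu\leq\KL(\nu\|\mu)+\log\int q^{\phi}\,d\mu .
\end{equation}

Let $\nu$ be a compactly supported probability measure on $X$. For a compact subgroup $J\subset G$, let $J\nu$ be the average of $\nu$ over $J$. Put
\[
\df_J(\nu)=\KL(\nu\|J\nu),\qquad\text{and}\qquad\D(\nu;J)=\KL(J\nu\|m_X)\quad\text{if $J$ is open.}
\]
Thus $\D(\nu;J)$ is the entropy that $\nu$ is missing at resolution $J$. If $\mu$ is $J$-invariant, then $\KL(\nu\|\mu)=\df_J(\nu)+\KL(J\nu\|\mu)$. These facts give the following rules.
\begin{enumerate}
\item[(E1)] If $\mu$ is $J$-invariant, then $\df_J(\nu)\leq\KL(\nu\|\mu)$. This is at most $E$ if $\nu\leq q^E\mu$. Also, $\df_J(\nu)$ increases with $J$.
\item[(E2)] If $J\subset J'$, then $\D(\nu;J)-\D(\nu;J')=\KL(J\nu\|J'\nu)$ lies between $0$ and $\log[J':J]$. If $J'=JJ''$, it is at most $\df_{J''}(\nu)$.
\item[(E3)] If $J_1J_2$ is a group, then
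\[
\D(\nu;J_1)+\D(\nu;J_2)\leq\D(\nu;J_1\cap J_2)+\D(\nu;J_1J_2).
\]
\item[(E4)] $\D(g\nu;J)=\D(\nu;g^{-1}Jg)$. If $\nu$ is carried by a $J$-invariant set $\Omega$, then $\D(\nu;J)\geq-\log m_X(\Omega)$.
\item[(E5)] If $\nu=\Ex\,\nu_t$ is a mixture, then $0\leq\Ex\,\D(\nu_t;J)-\D(\nu;J)\leq\Ex\,\KL(\nu_t\|\nu)$.
\end{enumerate}
For (E3), apply $J_2$ to both arguments of $\KL((J_1\cap J_2)\nu\|J_1\nu)$.

\begin{propos}\label{prop:mono}
For all $\vare>0$ and $L\geq1$ there is $\delta>0$ with the following property. Let $R\geq1/\delta$ and $R\leq\ell\leq LR$ be integers. If $\df_{\sU_0}(\nu)\leq\delta R$, then
\[
\D(a^\ell\nu;G_R)\leq\D(\nu;H_0G_R)+\vare R .
\]
\end{propos}

The proof uses a lemma about a single irreducible module.

\begin{lemma}\label{lem:polar}
Let $V=\Sym^k\cO^2$ with $k<p$. Let $Y$ be the span of the $e$ lowest weight vectors, and put $\rho=1-e/(k+1)$. Given $\vare_0>0$, for every large power of two $b$ there is a nonzero $P\in\mathbb F_p[t_1,\dots,t_b]$ with the following property.

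Let $\bar V=V/\pi^nV$ for some $n$. Let $\Phi$ be a function on submodules of $\bar V$ with $\Phi(\bar V)=0$ and
\begin{gather*}
\Phi(Y_1)+\Phi(Y_2)\leq\Phi(Y_1\cap Y_2)+\Phi(Y_1+Y_2),\\
0\leq\Phi(Y_1)-\Phi(Y_2)\leq\log[Y_2:Y_1]\quad\text{if }Y_1\subset Y_2 .
\end{gather*}
Then, for all $t\in\cO^b$,
\[
\frac1b\sum_{i=1}^b\Phi(u(-t_i)\bar Y)\leq(\rho+\vare_0)\Phi(0)-\log|P(t)| .
\]
\end{lemma}

\begin{proof}
First treat the $t_i$ as indeterminates. We build a list of $2^j$ subspaces depending on $2^j$ variables, starting from the single subspace $u(-t_1)Y$. To pass from $j$ to $j+1$, take a second copy $t'$ of the variables and replace each entry $Z$ by the two entries
\[
Z(t)\cap Z(t'),\qquad Z(t)+Z(t').
\]
Thus the list of length $b$ is obtained from $(u(-t_i)Y)_{i\leq b}$ by repeatedly replacing two subspaces by their intersection and their sum. The average codimension remains $\rho(k+1)$.

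The space $Y$ is invariant under the lower triangular group. So each entry is an $\SL_2$-equivariant rational map from a power of $\mathbb P^1$ to a Grassmannian. If $Z(t)=Z(t')$, then $Z$ is constant, hence invariant, hence $0$ or the whole space. For every other entry, the intersection has smaller dimension than $Z$. So along a random branch, a nontrivial entry becomes $0$ within $k$ steps with probability at least $2^{-k}$. Trivial entries stay trivial. For large $b$, at most $\vare_0b$ entries are therefore nontrivial, and at most $\rho b$ entries are $0$.

Choose a polynomial basis of each subspace which occurs. Take a nonzero minor of maximal size for each basis, and for each union of two bases whose sum is formed. Let $P$ be the product of these minors. If $P(t)\neq0$, specialization at $t$ commutes with all our sums and intersections. Now replace each subspace by the image in $\bar V$ of its unit ball. The sum of two unit balls has index at most $|P'(t)|^{-1}$ in the unit ball of the sum, where $P'$ is the corresponding minor. So each replacement lowers $\sum\Phi$ by at most $-\log|P'(t)|$. At the end, $\sum\Phi\leq(\rho+\vare_0)b\,\Phi(0)$.
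\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:mono}]
We may assume $\vare<1/20$, and it suffices to obtain an error $O(\vare R)$. Choose $\vare_0=\vare/L$, then a large integer $M$, and then $\delta$. Put
\[
E=\delta R,\qquad\sigma=\lfloor\ell/M\rfloor,\qquad\nu_j=a^{j\sigma}\nu .
\]
Since $a^{-1}\sU_0a\subset\sU_0$, we have $\df_{\sU_0}(\nu_j)\leq E$ for all $j\geq0$. We take $M$ so large that $10\omega\sigma\leq\vare R$.

\smallskip
\emph{Step 1: boxes.} Put $R^+=\lfloor1.2R\rfloor$ and $\sU'=\sU_{-2\omega\sigma}$. Let $H_n$ be the image under $\psi$ of the principal congruence subgroup of level $\pi^n$. For $\mathbf n=(n_0,\dots,n_r)$, put
\[
B(\mathbf n)=\sU'\,H_{n_0}\,\lg^{-1}\Bigl(\pi^{R^+}\h_\cO\oplus\bigoplus_{i\geq1}\pi^{n_i}V_i\Bigr).
\]
By \S\ref{sec:sl2}, this is an open subgroup normalized by $\sU_0$ whenever $0.8R\leq n_i\leq R^+$ for all $i\geq1$. Call $\mathbf n$ \emph{admissible} if $\vare R\leq n_0\leq1.1R$ and $0.9R\leq n_i\leq1.1R$ for $i\geq1$.

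Put $V_0=\h_\cO/\cO z$ and $k_0=1$. As a $\sU_0$-module, $V_0$ is isomorphic to $\Sym^1\cO^2$. We give it the weights $\pm1$ of that module, although $a$ acts on it with weights $0$ and $-2$. This shift is the source of the group $H_0$ in the conclusion.

Fix an admissible $\mathbf n$. Put $\mathbf n'=(n_0-\sigma,n_1,\dots,n_r)$ and $B^\pm=B((n_i'\pm k_i\sigma)_i)$. The group $\sU'H_{n_0-2\sigma}$ lies in $H_{2\omega\sigma}$, so it acts trivially on each summand below. Hence $B^+$ is normal in $B^-$, and there is a $\sU_0$-equivariant isomorphism
\[
B^-/B^+\cong\bigoplus_{i=0}^r\pi^{n_i'-k_i\sigma}V_i\big/\pi^{n_i'+k_i\sigma}V_i .
\]
The group $C=\sU'a^{-\sigma}B(\mathbf n)a^\sigma$ lies between $B^+$ and $B^-$. It corresponds to the submodule in which the basis vector of weight $\lambda$ in $V_i$ is multiplied by $\pi^{n_i'+\lambda\sigma}$. By (E4) and (E2),
\begin{equation}\label{eq:step1}
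\D(\nu_{j+1};B(\mathbf n))\leq\D(\nu_j;C)+E .
\end{equation}

\smallskip
\emph{Step 2: comparing conjugates of $C$ with boxes.} List the pairs $(i,e)$ with $1\leq e\leq k_i$ in nonincreasing order of $\rho=1-e/(k_i+1)$. This gives numbers $\rho_0\geq\dots\geq\rho_{l_0-1}$ and a chain of boxes
\[
B^-=\Theta_0\supset\dots\supset\Theta_{l_0}=B^+,
\]
in which the step $(i,e)$ increases the $i$th depth by $2\sigma$. At that step $\Theta_l/\Theta_{l+1}\cong V_i/\pi^{2\sigma}V_i$, and the image of $C\cap\Theta_l$ is spanned by the $e$ lowest weight vectors.

Let $C_\tau=u(-\tau)Cu(\tau)$ for $\tau\in\cO$. Fix any measure, and omit it from the notation. By (E3),
\begin{align*}
\D(C_\tau)-\D(\Theta_0)&=\sum_l\bigl[\D(C_\tau\Theta_{l+1})-\D(C_\tau\Theta_l)\bigr]\\
&\leq\sum_l\bigl[\D((C_\tau\cap\Theta_l)\Theta_{l+1})-\D(\Theta_l)\bigr].
\end{align*}
Apply Lemma~\ref{lem:polar} to each term, with a common $b$, and sum by parts. Put $\rho_{-1}=1$ and $\rho_{l_0}=0$. We obtain a nonzero polynomial $P$, depending only on $\vare_0$ and the $k_i$, such that for all $t\in\cO^b$
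\begin{equation}\label{eq:step2}
\frac1b\sum_{i=1}^b\D(C_{t_i})\leq\sum_{l=0}^{l_0}(\rho_{l-1}-\rho_l)\D(\Theta_l)+O(\vare_0\sigma)-\log|P(t)| .
\end{equation}
The sum on the right equals $\Ex\,\D(B(\mathbf n'+\sigma\xi))$, for a random integer vector $\xi$ whose law depends only on the $k_i$. We have $|\xi_i|\leq k_i$ and
\[
\Ex\,\xi_i=-k_i+2\sum_{e=1}^{k_i}\Bigl(1-\frac e{k_i+1}\Bigr)=0 .
\]

\smallskip
\emph{Step 3: sampling the directions.} Let $\bar\nu=\sU_0\nu_j$ and $\phi=d\nu_j/d\bar\nu$. Choose $y$ with law $\bar\nu$. Given $y$, choose $t_1,\dots,t_b\in\cO$ independently with density $\phi(u(\cdot)y)$. Each $u(t_i)y$ has law $\nu_j$. The law of $(y,t)$ has relative entropy $b\df_{\sU_0}(\nu_j)\leq bE$ with respect to $\bar\nu\otimes dt$. Let $\bar\nu_t$ be the law of $y$ given $t$. By the chain rule, both $\Ex\,\KL(\bar\nu_t\|\bar\nu)$ and $\KL(\operatorname{law}(t)\|dt)$ are at most $bE$. By \eqref{eq:remez} and \eqref{eq:DV}, it follows that $\Ex(-\log|P(t)|)=O_{\vare_0}(E+1)$.

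Since $\nu_j=\Ex\,u(t_i)\bar\nu_t$, rule (E5) gives $\D(\nu_j;C)\leq\Ex\,\D(\bar\nu_t;C_{t_i})$. Since $\sU_0$ normalizes $\Theta_l$, it also gives
\[
\Ex\,\D(\bar\nu_t;\Theta_l)\leq\D(\bar\nu;\Theta_l)+bE\leq\D(\nu_j;\Theta_l)+bE .
\]
Apply \eqref{eq:step2} to $\bar\nu_t$, take expectations, and use \eqref{eq:step1}. Put $\theta=\lfloor(1-2\vare)R/M\rfloor\leq\sigma$. Replacing $n_0-\sigma$ by $n_0-\theta$ only increases $\D$. With $\mathbf e_0=(1,0,\dots,0)$, we conclude that
\begin{multline}\label{eq:onestep}
\D(\nu_{j+1};B(\mathbf n))\leq\Ex\,\D\bigl(\nu_j;B(\mathbf n-\theta\mathbf e_0+\sigma\xi)\bigr)\\
+O(\vare_0\sigma)+O_{\vare_0}(E+1).
\end{multline}

\smallskip
\emph{Step 4: iteration.} We have $B(R,\dots,R)=\sU'G_R$ and $0\leq\ell-M\sigma<M$. So
\[
\D(a^\ell\nu;G_R)\leq\D(\nu_M;B(R,\dots,R))+E+O(M).
\]
Apply \eqref{eq:onestep} for $j=M-1,\dots,0$, with independent copies of $\xi$. Stop if the martingale $\sigma\sum\xi$ exceeds $\vare R$ in some coordinate. Until then the depths are admissible. By Kolmogorov's inequality, we stop with probability $O(L^2/(\vare^2M))$.

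If we never stop, the final box contains $H_{\lceil3\vare R\rceil+M}G_{R+\lceil\vare R\rceil}$. This group has index $q^{O(\vare R+M)}$ in $H_0G_R$. If we stop at time $j$ with box $B$, then $a^{-j\sigma}Ba^{j\sigma}$ contains $G_{R^+ +\omega\ell}$, which has index $q^{O(LR)}$ in $H_0G_R$. By (E2) and (E4), the difference $\D(a^\ell\nu;G_R)-\D(\nu;H_0G_R)$ is therefore at most
\[
O\Bigl(\vare R+\frac{L^3R}{\vare^2M}+\vare_0\ell\Bigr)+O_{\vare_0}(M(E+1)).
\]
This is $O(\vare R)$ when $M$ is large and $\delta$ is small.
\end{proof}

\begin{coro}\label{cor:pullback}
Let $\vare,L,\delta,R,\ell$ be as in Proposition~\ref{prop:mono}, and let $\Omega\subset X$ be $G_R$-invariant. Then the set
\[
\Omega^*=G_R\bigl\{y:|\{t\in\cO:a^\ell u(t)y\in\Omega\}|\geq q^{-\delta R}\bigr\}
\]
satisfies $m_X(\Omega^*)\leq q^{\vare R}m_X(\Omega)$.
\end{coro}

\begin{proof}
Let $\Omega'\subset\Omega^*$ be a finite union of $G_R$-orbits. In each of them pick a point $y$ from the set in braces, and give it weight $m_X(G_Ry)/m_X(\Omega')$. Let $\nu$ be the law of $u(t)y$, where $t$ is uniform subject to $a^\ell u(t)y\in\Omega$. By (E1), $\df_{\sU_0}(\nu)\leq\delta R$. Since $\sU_0\subset H_0$, we have $\D(\nu;H_0G_R)\leq-\log m_X(\Omega')$. By (E4), $\D(a^\ell\nu;G_R)\geq-\log m_X(\Omega)$. Now apply the proposition.
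\end{proof}

\section{Two conjugate tori}

\begin{lemma}\label{lem:tori}
Let $v=\sum v_\lambda\in\g^+_\cO$ and $\varphi=\exp v$. Let $\rho$ be a compactly supported probability measure on $X$ which is invariant under an open subgroup. Then, for every $\lambda$,
\[
\df_{\exp(\cO v_\lambda)}(\rho)\ll\df_{A_0}(\rho)+\df_{A_0}(\varphi\rho)+1 .
\]
\end{lemma}

\begin{proof}
To make the constant independent of $v$, we work in a universal group. Let $\mathfrak n$ be the free graded Lie algebra over $\mathbb F_p$ on generators $X_\lambda$ of degree $\lambda$, for $1\leq\lambda\leq\omega$, modulo the terms of degree greater than $\omega$. Its class is less than $p$, so it defines a unipotent group. Put
\[
\mathbf L=\mathbb G_m\ltimes\exp\mathfrak n,\qquad\varphi_0=\exp\sum X_\lambda .
\]
Let $\mathbf T_i=\mathbb G_m$ for odd $i$, and $\mathbf T_i=\varphi_0^{-1}\mathbb G_m\varphi_0$ for even $i$. The group $\mathbf L(\cO)$ acts on $X$ through the homomorphism which sends $\cO^\times$ to $A_0$ and $X_\lambda$ to $v_\lambda$. Let $E=\df_{A_0}(\rho)+\df_{A_0}(\varphi\rho)$. Then $\df_{\mathbf T_i(\cO)}(\rho)\leq E$ for all $i$. By (E1), it suffices to prove that $\df_{\mathbf L(\cO)}(\rho)\ll E+1$.

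We claim that, for some $n$, the product map $\mathbf T_n\times\dots\times\mathbf T_1\to\mathbf L$ has surjective differential at some point over $\bar{\mathbb F}_p$. Let $\mathfrak s$ be the span of the conjugates of $\Lie\mathbf T_1$ and $\Lie\mathbf T_2$ by words in the two tori. It is invariant under all the corresponding conjugates of the tori, so it is a graded subalgebra. It contains the grading element $\mathsf h$ and also $\Ad(\varphi_0^{-1})\mathsf h$. The component of degree $\lambda$ of the latter is $\lambda X_\lambda$ plus brackets of generators of lower degree. Since $0<\lambda<p$, we get $\mathfrak s=\Lie\mathbf L$. Now the image of the differential is a translate of the sum of the conjugates of the $\Lie\mathbf T_i$ by the partial products. For large $n$, the partial products can be made to pass through any given finite set of words. This proves the claim.

Let $\theta$ be the image in $\mathbf L(\cO)$ of Haar measure on $\prod\mathbf T_i(\cO)$, and let $m_L$ be Haar measure on $\mathbf L(\cO)$. Choose $\dim\mathbf L$ of the variables with a nonzero Jacobian $P$, and fix the others. By Hensel's lemma, on a ball of radius $q^{-j-1}$ on which $|P|\geq q^{-j}$, the product map is injective and scales measure by $|P|$, up to a constant. Together with \eqref{eq:remez}, this gives
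\[
\theta(Y)\ll q^{O(j)}m_L(Y)+q^{-cj}
\]
for all $j\geq1$ and all Borel sets $Y$. So $\theta(Y)\ll m_L(Y)^c$, and the density of $\theta$ lies in $L^{1+c}$ for some $c>0$. Applying \eqref{eq:DV} to $c\log(d\theta/dm_L)$, we get
\begin{equation}\label{eq:KLcompare}
\KL(\kappa\|m_L)\ll\KL(\kappa\|\theta)+1
\end{equation}
for every probability measure $\kappa$ on $\mathbf L(\cO)$.

Let $f=d\rho/dm_X$, and let $y_0$ have law $\rho$. Given $y_{i-1}$, choose $s_i\in\mathbf T_i(\cO)$ with density proportional to $f(s_iy_{i-1})$, and put $y_i=s_iy_{i-1}$. Each $y_i$ has law $\rho$. The law of $s_i$ given the past has expected relative entropy $\df_{\mathbf T_i(\cO)}(\rho)$ with respect to Haar measure. Let $\kappa_{y_0}$ be the law of $s_n\cdots s_1$ given $y_0$. By the chain rule, $\Ex\,\KL(\kappa_{y_0}\|\theta)\leq nE$.

Finally, $\rho=\Ex\,\kappa_{y_0}*\delta_{y_0}$ and $\mathbf L(\cO)\rho=\Ex\,m_L*\delta_{y_0}$. Joint convexity and \eqref{eq:KLcompare} give $\df_{\mathbf L(\cO)}(\rho)\ll E+1$.
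\end{proof}

\section{Non-concentration of expanding translates}

For $\Omega\subset X$ and positive integers $R$ and $C$, put
\[
\cE(\Omega,R,C)=\{y:a^{CR}y\in\Omega,\text{ and }a^ty\in\cD[R,CR]\text{ for }0\leq t\leq CR\}.
\]
Most of the work in Theorem~\ref{thm:main} goes into the following estimate.

\begin{propos}\label{prop:main}
Let $1\leq k\leq\dim\g^+$ and $\eta>0$. There are an integer $C$ and $\vare>0$ such that the following holds for all large $R$. Let $\fw\subset\g^+$ be a graded subalgebra of dimension $k$ which contains $z$, and put $W=\exp\fw_\cO$. Let $\Omega$ be $G_R$-invariant with $m_X(\Omega)\leq q^{-\eta R}$. Then, for every $x\in X$,
\[
|\{w\in W:wx\in\cE(\Omega,R,C)\}|\leq q^{-\vare R}.
\]
\end{propos}

We first describe how two nearby $W$-orbits separate under $a$.

\subsection{Parallel orbits}\label{sec:tubes}
Assume $\fw\neq\g^+$, and fix a large $m$. Let $\mathfrak q$ be a graded complement of $\fw_\cO$ in $\g^+_\cO$. Every element of the group $G_mG^+$ can be written uniquely as
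\[
g=g^-\exp(v(g))\,w,\qquad g^-\in P_m,\quad v(g)\in\mathfrak q,\quad w\in W.
\]
To see this, use the block triangular decomposition and then solve for $v$ and $w$ one weight at a time. The factors are rational functions of $g$, of bounded degree and with coefficients in $\cO$. Their denominators are products of principal minors, so they are congruent to $1$ modulo $\pi^m$. If $g\in G_n$, all three factors lie in $G_n$.

For $j\geq m$, let $Q_j$ be the group $G_m\cap a^{-j}G_mG^+a^j=P_m\,a^{-j}G^+a^j$. Put
\begin{gather*}
Z_j=Q_jW=\{g\in G_mW:\|\Ad(a^j)v(g)\|\leq1\},\\
\cF_j=\{g\in G_mW:Z_jg=Z_j\},\qquad B_j=\cF_j\cap Q_j,\qquad W_m=W\cap G_m .
\end{gather*}
Two points differ by an element of $\cF_j$ when their $W$-orbits stay parallel up to time $j$.

The set $Z_j$ is a finite union of cosets of $G_{\omega j}$. So $g\in\cF_j$ if and only if $Wg\subset Z_j$. It follows that the groups $\cF_j$ decrease with $j$, that $G_{\omega j}W\subset\cF_j\subset Z_j$, and that
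\begin{equation}\label{eq:FB}
\cF_j=B_jW,\qquad\cF_j\cap G_m=B_jW_m .
\end{equation}
For $g\in\cF_j$ and $w\in W$, put $\Phi_g(w)=\Ad(a^j)v(wg)\in\mathfrak q$.

\begin{lemma}\label{lem:tubes}
The following hold uniformly in $\fw$, $m$, $j$ and $g\in\cF_j$.
\begin{enumerate}
\item If $w\in W_m$, then $\|\Phi_g(w)-\Phi_g(1)\|\ll q^{-m}$.
\item If $g\notin\cF_{j+R}$, then $|\{w\in W:\|\Phi_g(w)\|<q^{-(\omega+1)R}\}|\ll q^{-cR}$.
\item Let $\zeta\in\g^*$ have norm $1$ and vanish on $\fw$ and on every $\g_\lambda$ with $\lambda\leq0$. Then $|\zeta(\Ad(g)z)|\leq q^{-\lfloor j/2\rfloor}$.
\end{enumerate}
\end{lemma}

\begin{proof}
In exponential coordinates on $W$, the map $\Phi_g$ is a polynomial of bounded degree divided by a function congruent to $1$ modulo $\pi^m$. The numerator is bounded by $1$, so it has bounded coefficients. This gives (1). If $g\notin\cF_{j+R}$, then $\sup\|\Phi_g\|>q^{-\omega R}$, and \eqref{eq:remez} gives (2).

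For (3), put $n=\lfloor j/2\rfloor$. The element $g'=gu(\pi^n)g^{-1}$ lies in $\cF_j\cap G_n$. Its three factors lie in $G_n$, and $\|v(g')\|\leq q^{-j}$. So, modulo $\pi^{2n}$, the part of $g'-1\equiv\pi^n\Ad(g)z$ of positive weight lies in $\fw$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
We use descending induction on $k$.

Suppose first that $W=G^+$. We may assume that $Wx$ meets $\cD(R)$. By \eqref{eq:cell}, the measure $G_RW\delta_x$ then has density at most $q^{O(R)}$. Now $G_RW=P_RW$, and $a^{-CR}\Omega$ is $P_R$-invariant. So Theorem C gives
\[
|\{w:a^{CR}wx\in\Omega\}|=(G_RW\delta_x)(a^{-CR}\Omega)\leq m_X(\Omega)+q^{O(R)-cCR}.
\]
This suffices when $C$ is large.

Now let $k<\dim\g^+$, and let $C',\vare'$ be the constants for $k+1$ and $\eta/2$.

\smallskip
\emph{Step 0: constants.} We make the following choices, in this order. All scales are fixed multiples of $R$.
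\begin{itemize}
\item Put $r_0=(\omega+1)R$ and $S'=(\omega+2d+2)C'R$.
\item Put $S=C_2R$ and $m=2S$. The integer $C_2$ is large in terms of $C'$, $C_1$ and the constants of Theorem B used in Step 5.
\item Let $\vare_1$ be a small multiple of $\vare'/C_2$.
\item Let $N_1$ be an integer which is a large multiple of $C_2/\vare_1$. Put $J=C_3^{N_1+1}m$. Here $C_3$ is the integer found in Step 1, which depends on none of these choices.
\item Define $C$ by $CR=2J+S+r_0+C'R+R$.
\item Put $\vare_2=\min(\vare_1,S/J)$. Let $\delta\leq\vare_2$ be small enough for Proposition~\ref{prop:mono}, both with $(\vare_2,1)$ and with $(\eta/2,C)$ in place of $(\vare,L)$.
\item Let $\vare$ be a small multiple of $\min(\delta,\vare')$, and put $E=\vare R$.
\end{itemize}
Let $\mathcal J$ be the set of multiples of $R$ in $[m,J]$. Its size does not depend on $R$.

Suppose that the conclusion fails for $x$. Put $\mu=a^JW\delta_x$ and $\cE_0=a^J\cE(\Omega,R,C)$, so that $\mu(\cE_0)>q^{-E}$. The measure $\mu$ is invariant under $W$ and under $\sU_{2J}$, and it is carried by finitely many $W$-orbits.

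It is convenient to make the action of $G_0$ free. Replace each orbit $G_0y_0$ by its finite cover $G_0$, and lift $\mu$ uniformly along the fibers. The lift is still $W$-invariant. We pull back sets and functions from $X$ without changing notation. All entropies refer to images of measures in $X$.

Let $\mu'$ be the restriction of $\mu$ to the $W$-orbits in which $\cE_0$ has density at least $q^{-E-1}$. It is $W$-invariant, and $\mu'(\cE_0)\geq q^{-E}/2$.

\smallskip
\emph{Step 1: times at which orbits separate.} Put $M_j(y)=\mu'(\cF_jy)$ for $j\in\mathcal J$. By Lemma~\ref{lem:tubes}(3), we may apply Lemma~\ref{lem:closing} to $\cF_j$, with $h=\lfloor j/(3C_1)\rfloor\geq R$ and $n=2J$. Since $\cE_0\subset\cD[R,CR]$, we obtain
\[
M_j(y)\leq q^{E+1}\mu(\cF_jy\cap\cE_0)\leq q^{E+1-h}\leq q^{-c_1j}
\]
for a constant $c_1>0$. By \eqref{eq:cell} and the inclusion $G_{\omega j}\subset\cF_j$, only $q^{O(j)}$ orbits of $\cF_j$ meet $\cE_0$. So there is a constant $c_2$ such that $M_j\geq q^{-c_2j}$ on $\cE_0$, outside a set of $\mu'$-measure at most $q^{-j}$.

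Let $C_3=\lceil2c_2/c_1\rceil$, and let $y\in\cE_0$ avoid these exceptional sets. On each of the $N_1+1$ intervals $[C_3^im,C_3^{i+1}m]$, the function $-\log M_j(y)$ increases by at least $c_1C_3^{i+1}m/2$. So each of the corresponding half-open intervals contains some $j\in\mathcal J$ with
\begin{equation}\label{eq:split}
M_{j+R}(y)\leq q^{-c_1R/2}M_j(y).
\end{equation}

\smallskip
\emph{Step 2: times at which entropy hardly grows.} Let $\mu_y=W_m\delta_y$. Let $\iota_j(y)$ be the logarithm of the density of $G_Sa^j\mu_y$ at $a^jy$. Suppose that $j\geq m$ and that $\nu\leq q^{\delta S}\mu_y$ is a probability measure. Then
\[
\D(a^j\nu;G_S)-\int\iota_j\,d\nu=\KL(G_Sa^j\nu\|G_Sa^j\mu_y)\in[0,\delta S].
\]
The measure $a^j\mu_y$ is $W$-invariant, so $\df_{\sU_0}(a^j\nu)\leq\delta S$. Proposition~\ref{prop:mono}, with both $R$ and $\ell$ replaced by $S$, now gives
\begin{equation}\label{eq:plateau}
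0\leq\df_{H_0}(G_Sa^j\nu)\leq\int(\iota_j-\iota_{j+S})\,d\nu+2\vare_2S .
\end{equation}

The set $\{\iota_{j+S}>\iota_j+2\vare_2S\}$ has $\mu_y$-measure less than $q^{-\delta S}$, since otherwise conditioning on it would contradict \eqref{eq:plateau}. The set $\{\iota_j<-S\}$ has $\mu_y$-measure at most $q^{-S}$. Both bounds also hold for $\mu$, which is an average of the $\mu_y$. On $\cE_0$ we have $\iota_j\leq O(S)$ for all $j\leq J+S$, by \eqref{eq:cell}.

Let $y\in\cE_0$ avoid these exceptional sets. Sum $\iota_j(y)-\iota_{j+S}(y)$ along each of the $C_2$ progressions of step $S$ in $\mathcal J$. Each sum telescopes to $O(S)$. Its negative terms total $O(S)$ in absolute value, because $\vare_2J\leq S$. So all but $O(C_2/\vare_1)\leq N_1$ elements $j\in\mathcal J$ satisfy
\begin{equation}\label{eq:flat}
\iota_j(y)-\iota_{j+S}(y)\leq\vare_1S .
\end{equation}

Hence, for every $y\in\cE_0$ outside the exceptional sets of Steps 1 and 2, some $j\in\mathcal J$ satisfies both \eqref{eq:split} and \eqref{eq:flat}. For large $R$ those sets have total measure less than $q^{-E}/4$. So we can fix one $j$, and a set $\cE_1\subset\cE_0$ with $\mu'(\cE_1)\geq q^{-2E}$, on which both inequalities hold.

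\smallskip
\emph{Step 3: a pair of orbits.} Define a measure of mass at most $1$ by
\[
\mathbb P=\sum_{\mathsf B}\frac{\mu'|_{\mathsf B}\otimes\mu'|_{\mathsf B}}{\mu'(\mathsf B)},
\]
where $\mathsf B$ runs over the $B_j$-orbits of positive measure. By the Cauchy--Schwarz inequality, $\mathbb P(\cE_1\times\cE_1)\geq q^{-4E}$.

By \eqref{eq:FB}, a $W$-orbit gives equal mass to all the $B_j$-orbits in its $\cF_j$-orbit. So $\mathbb P$ can be described as follows. Choose an $\cF_j$-orbit according to $\mu'$. Choose two $W$-orbits in it independently according to $\mu'$. Then choose a uniformly distributed pair $(y,y')$ of points of these two orbits, subject to $y'\in B_jy$. Given the two $W$-orbits, each point is uniform on its orbit. By the second identity in \eqref{eq:FB}, the same holds for $W_m$-orbits.

Write $y'=gy$ with $g\in B_j$. By \eqref{eq:split}, the pairs with $y\in\cE_1$ and $g\in\cF_{j+R}$ have mass at most $q^{-c_1R/2}$. Suppose instead that the two $W$-orbits are $Wy_1$ and $Wg_1y_1$, with $g_1\notin\cF_{j+R}$. Then $y'=wg_1y_1$ with $w$ uniform, and $\Phi_g(1)=\Phi_{g_1}(w)$. By Lemma~\ref{lem:tubes}(2), the set
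\[
\mathcal G=\{(y,gy)\in\cE_1\times\cE_1:g\in B_j,\ \|\Phi_g(1)\|\geq q^{-r_0}\}
\]
therefore has mass at least $q^{-4E}-O(q^{-cR})\geq q^{-5E}$.

Fix two $W_m$-orbits given which $\mathcal G$ has probability at least $q^{-5E}$. Fix a pair $(y_0,g_0y_0)\in\mathcal G$ on these orbits. Condition $\mathbb P$ on the two orbits and on $\mathcal G$, and let $\nu$ and $\nu'$ be the marginals. They are carried by $\cE_1$, and
\[
\nu\leq q^{5E}\mu_{y_0},\qquad\nu'\leq q^{5E}\mu_{g_0y_0}.
\]

\smallskip
\emph{Step 4: a new direction.} Put $v=\Phi_{g_0}(1)\in\mathfrak q$ and $\varphi=\exp v$. Every pair $(y,gy)$ on our two orbits has $g\in wg_0W_m$ for some $w\in W_m$. If also $g\in Q_j$, then $a^jga^{-j}\in P_m\exp(\Phi_{g_0}(w))W$. So Lemma~\ref{lem:tubes}(1) gives
\begin{equation}\label{eq:disp}
a^jga^{-j}\in G_S\,\varphi\,W .
\end{equation}
Apply this to $g=g_0$ and to $g=(a^{-j}wa^j)g_0$, for $w\in W$. We find that $W\varphi\subset G_S\varphi W$. Thus $\varphi$ normalizes $G_SW$.

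Put $\rho=G_SWa^j\nu$. By \eqref{eq:disp}, $G_SWa^j\nu'=\varphi\rho$. The group $A_0\subset H_0$ normalizes $W$, so averaging over $W$ does not increase $\df_{A_0}$. By \eqref{eq:plateau} and \eqref{eq:flat}, both $\df_{A_0}(\rho)$ and $\df_{A_0}(\varphi\rho)$ are at most $3\vare_1S$. Choose $\lambda$ with $\|v_\lambda\|\geq q^{-r_0}$, and put $V=\exp(\cO v_\lambda)$. Lemma~\ref{lem:tori} gives $\df_V(\rho)\ll\vare_1S+1$.

The map $\Ad\varphi$ preserves $\fw_\cO$ modulo $\pi^S$. So does its logarithm $\ad v$, and by the grading so does $\ad v_\lambda$. In particular $G_SVW$ is a group. Also $\KL(G_Sa^j\nu\|\rho)\leq5E$ by (E1). So (E2) and the choice of $\vare_1$ and $\vare$ give
\begin{equation}\label{eq:newdef}
\KL(G_Sa^j\nu\,\|\,G_SVWa^j\nu)\leq5E+O(\vare_1S+1)\leq\vare'R/4 .
\end{equation}

\smallskip
\emph{Step 5: a larger subalgebra.} Let $\hat v$ be a multiple of $v_\lambda$ of norm $1$. The graded module $\fw_\cO\oplus\cO\hat v$ is a direct summand of $\g^+_\cO$. Modulo $\pi^{S-r_0}$ it is a Lie algebra in which $\fw_\cO$ is an ideal.

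Consider the equations $[e_\alpha,e_\beta]=\sum_\gamma c_{\alpha\beta}^\gamma e_\gamma$. Here $e_1=z$, and the unknowns are the $c_{\alpha\beta}^\gamma$ and vectors $e_2,\dots,e_{k+1}$ of prescribed weights. There are finitely many such systems. If $C_2$ is large, Theorem B gives a graded subalgebra $\fw'\ni z$ of dimension $k+1$ with
\[
\fw'_\cO\equiv\fw_\cO\oplus\cO\hat v\pmod{\pi^{S'}}.
\]
The group $W'=\exp\fw'_\cO$ is contained in $G_{S'}\exp(\cO\hat v)W$.

The group $a^{r_0}G_SVWa^{-r_0}$ contains $\exp(\cO\hat v)$ and $W$. Also $a^{r_0}G_Sa^{-r_0}\subset G_{S'}$. Apply $a^{r_0}$ and then $G_{S'}$ to both measures in \eqref{eq:newdef}. The second measure becomes $W'$-invariant. So $\nu_1=G_{S'}a^{j+r_0}\nu$ satisfies
\begin{equation}\label{eq:Wprime}
\df_{W'}(\nu_1)\leq\vare'R/4 .
\end{equation}

\smallskip
\emph{Step 6: contradiction.} Put $\ell=CR-J-j-r_0-C'R$, which lies in $[R,CR]$. Let $\Omega^*$ be the set in Corollary~\ref{cor:pullback}, so that $m_X(\Omega^*)\leq q^{-\eta R/2}$. Put $\cE'=\cE(\Omega^*,R,C')$. By the choice of $S'$, this set is $G_{S'}$-invariant.

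By the inductive hypothesis, $(W'\nu_1)(\cE')\leq q^{-\vare'R}$. Apply \eqref{eq:DV} to $\vare'R$ times the indicator function of $\cE'$, and use \eqref{eq:Wprime}. For large $R$, this gives $\nu_1(\cE')<1/2$.

On the other hand, $a^{j+r_0+C'R}\nu$ is carried by $a^{-\ell}\Omega$. It is at most $q^{5E}$ times a $\sU_0$-invariant probability measure. So its mass outside $\Omega^*$ is at most $q^{5E-\delta R}<1/2$. The Diophantine conditions in $\cE'$ hold at $a^{j+r_0}y$ for every $y\in\cE_0$. Hence $\nu_1(\cE')=(a^{j+r_0}\nu)(\cE')>1/2$. This contradiction completes the induction.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

We begin with the one-parameter group.

\begin{lemma}\label{lem:oneparam}
There is $A_1$ such that, for all $s\geq A_1$, $n\geq A_1s$ and $g\in G$, one of the following holds.
\begin{enumerate}
\item Theorem~\ref{thm:main}(1) holds with $\sU_n$ in place of $U_n$.
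\item Some non-invariant $\Delta$ satisfies $\|ug\Delta\|\leq q^{A_1s}$ for all $u\in\sU_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to obtain an error $O(q^{-cs})$, since we may then replace $s$ by a multiple of it. Let $f$ be $G_s$-invariant with $|f|\leq1$, and put $\bar f(y)=\int_{\sU_b}f(uy)\,du$. Let $b$ be a large fixed multiple of $s$. By Theorem C, $\bar f$ has variance at most $q^{-3s}$. So the set
\[
\Omega=\Bigl\{y:\Bigl|\bar f(y)-\int f\,dm_X\Bigr|>q^{-s}\Bigr\}
\]
has measure at most $q^{-s}$. It is $G_R$-invariant for $R=s+\omega b$.

Apply Proposition~\ref{prop:main} with $\fw=Kz$ and the constant $\eta=s/R$. If $n\geq2CR$, then $\sU_n$ is a union of cosets of $a^{CR}\sU_0a^{-CR}$. So the proportion of $u\in\sU_n$ with $ug\Gamma\in\Omega$ is at most
\[
q^{-\vare R}+\sum_{j=0}^{CR}\ \sum_{h=R}^{CR}\bigl|\{u\in\sU_n:a^{-j}ug\Gamma\notin\cD(h)\}\bigr| .
\]
We have $a^{-j}\sU_ng=\sU_{n-2j}a^{-j}g$, and $a^j$ distorts norms by $q^{O(s)}$. By Proposition~\ref{prop:avoid}, either (2) holds or each term of the sum is $O(q^{-cR})$. In the latter case (1) follows, since $f$ and $\bar f$ have the same average over $\sU_ng\Gamma$.
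\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix a ball $\mathcal N\subset\fu_0$ around $z$, all of whose elements have the form $z'=\Ad(k)z$ with $k\in G_0$. Call $(y,z')$ \emph{good} if the piece $\{\exp(tz')y:|t|\leq q^n\}$ equidistributes with error $q^{-2s}\|f\|_\infty$ for all bounded $G_{2s}$-invariant $f$. Choose $h=O(s)$ so that the bound in Proposition~\ref{prop:avoid} is at most $q^{-2s}$.

Suppose that $y=g'\Gamma\in\cD_\fu(h)$ and that $(y,z')$ is not good. Then $y\in X_{O(s)}$. Apply Lemmas~\ref{lem:oneparam} and~\ref{lem:subalg} at $k^{-1}y$. We obtain a proper $F$-subalgebra $\fm$ with
\[
q^{-O(s)}\leq\|\eta_\fm(g')\|\leq q^{O(s)},\qquad\|z'\wedge\eta_\fm(g')\|\leq q^{O(s)-n}.
\]
Apply Minkowski's theorem to the annihilator of $\Ad(g')\fm$ in $\Lambda_y$. For a suitable $h'=O(s)$ with $h'\geq h$, independent of $y$ and $z'$, we find $0\neq\xi\in\Lambda_y$ with
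\begin{equation}\label{eq:xi}
\|\xi\|\leq q^{h'},\qquad|\xi(z')|\leq q^{h'-n}.
\end{equation}

Suppose that also $y\in\cD_\fu(h')$. There are $q^{O(s)}$ nonzero $\xi\in\Lambda_y$ of norm at most $q^{h'}$, and each has $\|\xi|_\fu\|\geq q^{-O(s)}$. So \eqref{eq:xi} has a solution for a proportion at most $q^{O(s)-n}$ of the $z'\in\mathcal N$. If $A$ is large, this proportion is at most $q^{-2s}$.

Now apply Proposition~\ref{prop:avoid} to $g$, once with $h$ and once with $h'$. If its second alternative occurs in either case, Lemma~\ref{lem:subalg} gives (2). Otherwise $(ug\Gamma,z')$ is good for all but a proportion $3q^{-2s}$ of the pairs $(u,z')\in U_n\times\mathcal N$. Each group $\{\exp(tz'):|t|\leq q^n\}$ is contained in $U_n$. Averaging over $(u,z')$ therefore gives (1).
\end{proof}

\section{Some corollaries of Theorem~\ref{thm:main}}

We use Liouville's inequality: the nonzero values of a linear form with algebraic coefficients, at integral vectors $v$, are bounded below by a constant times a negative power of $\|v\|$.

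\begin{proof}[Proof of Theorem~\ref{thm:generic}]
Suppose that $\Ad(g^{-1})\fu$ lies in a proper $F$-subalgebra $\fm$. By (c), $\fm$ is not an ideal. Since $p\geq2N-1$, we have $\Ad(\exp w)=\exp(\ad w)$ for nilpotent $w$. So $g^{-1}Ug$ fixes $\mathbf v_\fm$. The orbit $Ux$ then lies in
\[
\{g'\Gamma:g'^{-1}g\mathbf v_\fm\in\Gamma\mathbf v_\fm\},
\]
which is closed and has measure zero. So it is not dense.

Now let $x$ be generic, and fix a large $s$. Only finitely many $\fm$ satisfy $\|\eta_\fm(g)\|\leq q^{As}$. For each of them, $z'\wedge\eta_\fm(g)\neq0$ for some $z'\in\fu_0$. So Theorem~\ref{thm:main}(2) fails for all large $n$. This proves equidistribution, and hence density.

In the algebraic case, Liouville's inequality gives $\max_{z'\in\fu_0}\|z'\wedge\eta_\fm(g)\|\geq q^{-O_x(s)}$ for these $\fm$. So (2) fails for $s=\lfloor\kappa n\rfloor$, when $\kappa$ is small and $n$ is large.
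\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:opp}]
Implied constants may depend on $Q$. Take $\G=\SL_3$ and $\Gamma=\SL_3(\cZ)$. Since $Q$ is isotropic, $\h=\mathfrak{so}(Q)$ is spanned by an $\mathfrak{sl}_2$-triple with nilpotent elements $z$ and $z^-$. Let $U=\exp(Kz)$, and put $g_\tau=\exp(\tau z^-)$ for $\tau\in\cO$. Apply Theorem~\ref{thm:main} to each $g_\tau\Gamma$, with $n'=\lfloor n/3\rfloor$ and with a large multiple $s'$ of $s$.

Suppose that its first alternative holds for some $\tau$. Given $\beta$, choose $w$ with $Q(w)=\beta$ and $1\ll\|w\|\ll q^s$. Choose $g_0\in\SL_3(K)$ of norm $q^{O(s)}$ with first column $w$. By \eqref{eq:cell}, the set $G_{4s}g_0\Gamma$ has measure greater than $q^{-s'}$, so $U_{n'}g_\tau\Gamma$ meets it. Hence $ug_\tau v\in G_{4s}w$ for some $u\in U_{n'}$ and some primitive $v\in\cZ^3$. Since $ug_\tau$ preserves $Q$, we get $|Q(v)-\beta|\ll q^{-2s}$ and $\|v\|\ll q^{2n'+s}$. This gives (1).

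Suppose instead that the second alternative holds for every $\tau$. Only $q^{O(s)}$ subalgebras can occur, so one subalgebra $\fm$ occurs for a set of $\tau$ of measure $q^{-O(s)}$. Apply \eqref{eq:remez} to $\tau\mapsto\Ad(g_\tau^{-1})z\wedge\mathbf v_\fm$. The vectors $\Ad(g_\tau^{-1})z$ span $\h$. So the unit ball of $\h$ is within $\vare=q^{O(s)-n'}$ of $\fm$, and $\vare$ is small when $A$ is large.

For $p\geq5$ we have $\mathfrak{sl}_3=\h\oplus\mathfrak r$, where $\mathfrak r\cong\Sym^4$ is irreducible. If $\dim\fm>3$, then $\fm$ contains a unit vector of $\mathfrak r$. Taking brackets with elements of $\fm$ close to $\h$, we would get $\fm=\mathfrak{sl}_3$. So $\dim\fm=3$, and $\fm$ is within $O(\vare)$ of $\h$.

The condition that a quadratic form be $\fm$-invariant is a linear system over $\cZ$ with coefficients of size $q^{O(s)}$. The form $Q$ solves it up to an error $q^{O(s)}\vare$. By Cramer's rule, if $A$ is large, the system has an integral solution $Q'\neq0$ with $\|Q'\|\leq q^{O(s)}$. This solution is $\h$-invariant up to $q^{O(s)}\vare$. The only $\h$-invariant forms are the multiples of $Q$, so (2) follows.

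For the last assertion, apply Liouville's inequality to the coordinates of $Q\wedge Q'$.
\end{proof}

\end{document}
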